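\documentclass[12pt]{amsart}
\usepackage[hmargin=28mm,vmargin=28mm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\bA}{\mathbf A}

\begin{document}
\title[The optimal $\Omega$-bound for partial sums]{The optimal $\Omega$-bound for the partial sums of completely multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a completely multiplicative function with $|f(n)|=1$ for all $n$. We prove that $\sum_{n\le x}f(n)=\Omega(\log x)$. This is the conjectured optimal rate in the completely multiplicative case of the Erd\H{o}s Discrepancy Problem. We also prove that modified Dirichlet characters are extremal: if the logarithmic mean square of the partial sums is $o((\log x)^2)$, then, up to a twist by $n^{it}$, $f$ is a primitive character modified at exactly one prime. The proof uses sieves, the circle method, the geometry of numbers and a concentration inequality for random matrices.
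\end{abstract}
\maketitle

\section{Introduction.}

We study $\Omega$-bounds\footnote{For positive $N(x)$, $M(x)=\Omega(N(x))$ means that $M(x)$ is not $o(N(x))$ as $x\to\infty$.} for
$$M(x):=\sum_{n\le x}f(n),$$
where $f$ is completely multiplicative and \emph{unimodular}, that is, $|f(n)|=1$ for all $n$. Such an $f$ is a \emph{modification} of a Dirichlet character $\chi$, with modification set $S$, if the set $S$ of primes with $f(p)\ne\chi(p)$ is finite.

Tao's solution \cite{Tao} of the Erd\H{o}s Discrepancy Problem shows that $M$ is always unbounded. The slowest known growth comes from modified characters. If we take the non-principal character modulo $3$ and put $f(3)=1$, then $M(n)$ counts the digits $1$ of $n$ in base $3$, so $M(x)\ll\log x$; see Borwein, Choi and Coons \cite{BCC}. Klurman, Mangerel, Pohoata and Ter\"av\"ainen \cite{KMPT} proved that $M(x)=\Omega(\log x)$ for every unimodular modified character. For primitive $\chi$, Aymone, Chaves and Ramos \cite{ACR} obtained $\Omega((\log x)^{(|S|-3)/2})$.

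Behind these works lies the belief that no other $f$ does better. A logarithmic rate was suggested by Erd\H{o}s and Graham \cite{EG}, and the conjecture that $M(x)=\Omega(\log x)$ for all unimodular completely multiplicative $f$ is recorded in \cite[Section 1]{KMT}. We prove it.

\begin{theorem}\label{main}
Let $f$ be completely multiplicative and unimodular. Then
$$\sum_{n\le x}f(n)=\Omega(\log x).$$
\end{theorem}

The example above shows that this is best possible. We deduce it from a description of the functions whose partial sums are small on average.

\begin{theorem}\label{structure}
Let $f$ be completely multiplicative and unimodular, and suppose that
\begin{equation}\label{hyp}
\frac1{\log X}\sum_{n\le X}\frac{|M(n)|^2}{n}=o\big((\log X)^2\big).
\end{equation}
Then, for some real $t$, the function $f(n)n^{-it}$ is a modification with $|S|=1$ of a primitive non-principal character of prime power conductor.
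\end{theorem}

Functions satisfying \eqref{hyp} exist. With $f(3)=-1$ in the example above, the digits are counted with alternating signs, and the left side of \eqref{hyp} is $O(\log X)$. Theorem \ref{structure} is a mean square counterpart of \cite[Conjecture 1.4]{KMT}, which predicts a similar conclusion from $M(x)\ll\log x$. We do not prove that conjecture, and we say nothing about sequences that are not multiplicative.

For general $f$, the bounds we know of in the literature have the form $\Omega((\log\log x)^c)$, and are due to McNamara \cite{Mc} and to Helfgott and Radziwi\l\l\ \cite{HR}. They come from estimates for two-point correlations. Such estimates now save a power of $\log x$ \cite{Pi,O1}, and for the M\"obius function the saving has reached $(\log x)^{1-\varepsilon}$ \cite{Li,Hu}. However, even a saving of $\log x$ at each shift would give only $\Omega(\sqrt{\log x})$ in Tao's argument.

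We work instead in intervals of length $H$ close to $(\log x)^2$, where the number of primes is comparable to $\sqrt H$, and we correlate $f$ with a test function. The ingredients are:
\begin{itemize}
\item a sieve decomposition in which only the integers that resemble primes are estimated trivially;
\item a Type II estimate that saves an arbitrary power of $\log x$;
\item the matrix Chernoff inequality;
\item the Vinogradov--Korobov zero free region and the Kubilius model.
\end{itemize}

The Type II estimate follows the determinant method of OpenAI \cite{O2}, developed further by L\"u, Wang and Wu (see \cite{Li}), Lichtman \cite{Li} and Hughes \cite{Hu}. The determinant equation, its major and minor arcs, the dilation that makes the graph local and the use of a high trace all belong to that method, which descends from \cite{HR,Pi}. We need a version that is uniform in the shift and has arbitrary coefficients. We prove it in full, estimating the trace by matrix concentration.

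Section \ref{notation} contains the notation and the results that we quote. Section \ref{tests} introduces test functions, and Section \ref{graph} proves the Type II estimate. In Section \ref{end} we construct two test functions and deduce both Theorems.

\section{Notation}\label{notation}

\subsection{Letters and norms}
The letters $p,q,b$, with or without a dash, denote primes, except that $b=1$ is allowed where we say so. We write $n\sim B$ for $B<n\le2B$, $e(y)=e^{2\pi iy}$, and $*$ for Dirichlet convolution. The parameter $X$ is large, and $L=\log X$. For functions on $\mathbb N$ we put
$$\langle F,G\rangle=\frac1L\sum_{n\le2X}\frac{F(n)\overline{G(n)}}n,\qquad \|F\|_r^r=\frac1L\sum_{n\le 2X}\frac{|F(n)|^r}n,\qquad \|F\|=\|F\|_2.$$
For a matrix, $\|\cdot\|$ is the operator norm. By Schur's test, its square is at most the product of the largest absolute row sum and the largest absolute column sum.

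\subsection{Asymptotic notation}
The symbols $\ll$, $\asymp$, $O$ and $o$ refer to $X\to\infty$. Implied constants may depend on $f$ and on fixed exponents, and they are ineffective.

\subsection{Quoted results}
We use freely the mean value theorem for Dirichlet polynomials, the large sieve, upper bound sieves, the Tur\'an--Kubilius inequality and Minkowski's theorems in the plane. We also use the following facts, in which $A$ is any fixed number.

\smallskip\noindent
(Q1) \emph{Van der Corput's estimate} \cite[Chapter 8]{IK}. There is an absolute $0<c_0<1/20$ such that, if $X^{1/20}\le Y\le X^2$, $|t|\le X^3$, and $\psi$ is supported on $y\asymp Y$ with $|\psi|+Y|\psi'|\le1$, then for every residue class
$$\sum_{n\equiv c\ (r)}\psi(n)n^{it}=\frac1r\int\psi(y)y^{it}dy+O(YX^{-c_0}).$$
We put $\varepsilon_0=c_0/100$, and we call $\cT\subset[-X^2,X^2]$ \emph{thin} if its measure is at most $X^{c_0}$. By duality and Plancherel's identity, (Q1) gives
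\begin{equation}\label{HM}
\int_{\cT}\Big|\sum_{n\sim Y}a_nn^{-it}\Big|^2dt\ll Y\sum_{n\sim Y}|a_n|^2\qquad(\cT\text{ thin}).
\end{equation}

\smallskip\noindent
(Q2) \emph{The Prime Number Theorem}, with the Vinogradov--Korobov region \cite{Kh} and Siegel's theorem. If $\chi$ has modulus at most $L^A$, $|t|\le X^5$ and $\exp(L^{0.9})\le x\le X$, then
$$\sum_{p\le x}\chi(p)p^{it}\log p=\one_{\chi\text{ principal}}\frac{x^{1+it}}{1+it}+O(xL^{-A}).$$

\smallskip\noindent
(Q3) \emph{The Kubilius model}, a consequence of the fundamental lemma of the sieve \cite[Chapter 3]{El}, \cite[Chapter 6]{IK}. Let $y_0=X^{1/(\log L)^2}$ and $r\le X^{1/100}$. Let $a$ be uniform in an interval of length at least $X^{1/4}$ on which the forms $ab+h$ and $ab'+h'$ are positive, where $b,b'$ are primes or $1$. Consider the joint law of $a\bmod r$ and of the exponents of the primes $p\le y_0$ in the two forms. Up to $O(L^{-A})$ in total variation, it is the same as for a Haar random $a\in\prod_p\mathbb Z_p$.

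\smallskip\noindent
(Q4) \emph{Vinogradov's bilinear estimate} \cite[Chapter 13]{IK}. If $|\vartheta-c/r|\le r^{-2}$ and $(c,r)=1$, then the matrix $(e(\vartheta y_1y_2))$, indexed by integers $|y_i|\le N_i$ with $N_i\ge1$, has squared norm
$$\ll (N_1N_2/r+N_1+N_2+r)\log(2N_1N_2r).$$

\smallskip\noindent
(Q5) \emph{The matrix Chernoff inequality} \cite[Theorem 1.1]{Tr}. Let $Z_i$ be independent positive semidefinite $n\times n$ matrices with $\|Z_i\|\le\rho$. With probability at least $1-n2^{-L}$,
$$\Big\|\sum Z_i\Big\|\le6\Big\|\sum\mathbb EZ_i\Big\|+L\rho.$$

\section{Proof of the main Theorem: test functions}\label{tests}

From now on $f$ satisfies \eqref{hyp}, so that $\|M\|=o(L)$. Let $z$ and $Z$ be the powers of $2$ with
$$L^{C_0}\le z<2L^{C_0},\qquad X^{\varepsilon_0}/2<Z\le X^{\varepsilon_0},$$
where $C_0\ge100$ is an absolute constant fixed in Section \ref{first}.

Let $0<\sigma\le1$. A function $g$ supported on $[X^{1/10},X]$ is a \emph{test function of size $\sigma$} if the following hold for all integers $|h|,|h'|\le L^4$.
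\begin{itemize}
\item[(T1)] $\sum_a|g(ab+h)|^2/a\ll\sigma^2L$ for $b\le z$, including $b=1$.
\item[(T2)] $\sum_ag(ab+h)\overline{g(ab'+h')}/a\ll L^{-20}$ for such $b,b'$, provided $bh'\ne b'h$.
\item[(T3)] $\sum_a\frac1a\big|\sum_{b\sim B}\beta_bg(ab+h)/b\big|^2\ll L^{-20}$ if $h\ne0$, $z\le B\le Z$ and $|\beta_b|\le1$.
\end{itemize}

\begin{lemma}\label{key}
Let $g$ be a test function of size $\sigma$, let $L\le H\le L^3$, and put
$$G(n)=\sum_hw_hg(n+h),\qquad w_h=\max\{0,1-|h|/H\}.$$
Let $f'$ be completely multiplicative, with $|f'|\le1$ and $f'(p)=f(p)$ for $p\le z$. Put $\kappa=\sum_{Z<p\le2X}|f(p)-f'(p)|/p$. Then
$$|\langle f,g\rangle|\ll|\langle f',G-g\rangle|+\sigma\Big(\frac{\|M\|}{\sqrt H}+\frac{\kappa^{1/4}\sqrt H}L\Big)+L^{-1/3}.$$
\end{lemma}

\begin{proof}
By a \emph{small range} we mean either the primes $b\sim B$, with $1\le B<z$ a power of $2$, or the single value $b=1$, with $B=1$. In a small range, $bh'=b'h$ forces either $(b,h)=(b',h')$ or $(h,h')=(bk,b'k)$ with $k\in\mathbb Z$. Hence (T1) and (T2) give, for any $|c_{b,h}|\le1$,
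\begin{equation}\label{orth}
\Big\|\sum_b\frac1b\sum_{|h|\le3H}c_{b,h}\,g(b\,\cdot+h)\Big\|\ll\sigma\sqrt K+L^{-5},\qquad K:=\lceil H/B\rceil.
\end{equation}
Since $|w_{h-1}-w_h|\le1/H$, summation by parts and the case $b=1$ give
$$\langle f,G\rangle\ll\sigma\|M\|/\sqrt H+L^{-1}.$$
It remains to bound $\langle F,G-g\rangle$, where $F=f-f'$.

Let $P_Z(n)$ be the largest prime factor of $n$ not exceeding $Z$, or $1$ if there is none. Each $n$ is uniquely $ab$ with $P_Z(a)\le b\le Z$, where $b$ is prime or $1$. We split $b$ into the value $1$ and dyadic ranges. In a given range, $a$ lies in $\mathcal A_B=\{a:P_Z(a)\le2B\}$. The identity
$$\one_{P_Z(a)\le b}=\int_0^1\sum_{0\le k<2B}e\big(\vartheta(b-P_Z(a)-k)\big)d\vartheta$$
separates $a$ from $b$ at the cost of a factor $O(\log2B)$. If $B\ge z$, we treat $f$ and $f'$ separately and apply Cauchy--Schwarz and (T3) for each $h\ne0$. These ranges contribute $O(L^{-5})$ in total.

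In a small range we have $F(ab)=f(b)F(a)$. So we must bound $\langle\alpha,\Psi-\Psi_0\rangle$, where $|\alpha|\le|F|\one_{\mathcal A_B}$, $|\beta_b|\le1$ and
$$\Psi(a)=\sum_b\beta_bG(ab)/b,\qquad\Psi_0(a)=\sum_b\beta_bg(ab)/b.$$
Put $\rho=(\log2B)/L$. Writing $a$ as a $2B$-smooth number times a product of primes exceeding $Z$, we find that $\|\alpha\|_1\ll\kappa\rho\ll\rho$. Together with (T1), this gives $\langle\alpha,\Psi_0\rangle\ll\sqrt\rho$.

If $K\ge2$, then $|w_{h-b}-w_h|\ll1/K$, so \eqref{orth} applies both to $\Psi$ and to $K(\Psi(\cdot+1)-\Psi)$. Therefore, for every $K$, the function $\Psi^*(a)=\max_{0\le k<K}|\Psi(a+k)|$ satisfies
$$\|\Psi^*\|\ll\sigma\sqrt K+L^{-5}.$$
Let $\alpha^*(a)=K^{-1}\sum_{0\le k<K}|\alpha(a+k)|$ for $X^{1/20}\le a\le3X/2$, and $\alpha^*(a)=0$ otherwise. Then $\langle\alpha,\Psi\rangle\ll\|\alpha^*\|\|\Psi^*\|$.

For $j\le3$ distinct shifts $k_i$, the upper bound sieve shows that the $a$ with all $a+k_i\in\mathcal A_B$ have density
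$$\ll\rho^j\prod_{i<i'}\Big(\frac{|k_i-k_{i'}|}{\varphi(|k_i-k_{i'}|)}\Big)^{O(1)}$$
in each dyadic interval of this range. The product is bounded on average over the shifts. Hence $\|\alpha^*\|_3^3\ll\rho^3+\rho/K^2$, and by H\"older's inequality
$$\|\alpha^*\|^2\le\|\alpha^*\|_1^{1/2}\|\alpha^*\|_3^{3/2}\ll\kappa^{1/2}(\rho^2+\rho/K).$$
Thus a small range contributes
$$\ll(\log2B)\big(\sigma\kappa^{1/4}\rho\sqrt{H/B}+\sqrt\rho\,\big).$$
Summing over the powers of two $B<z$ completes the proof.
\end{proof}

\section{The underlying graph}\label{graph}

We call a finitely supported $g$ \emph{$J$-uniform} if
$$\int_{\cT}\Big|\sum_{n\equiv c\ (r)}\frac{g(n)}{n^{1+it}}\Big|^2dt\le L^{-J}$$
for every thin $\cT$ and every residue class of modulus $r\le L^J$. This section proves the following Type II estimate.

\begin{proposition}\label{typeII}
There is an absolute integer $C$ with the following property. Fix an integer $A\ge1$, and put $J_1=100(A+2)$, $J_2=CJ_1$, $J_3=CJ_2$. Let $g=\lambda*\mu*u$ be $J_3$-uniform and supported on $[X^{1/10},X]$. Assume that $g,\lambda,\mu,u$ are $O(1)$, that $\lambda$ is supported on $L^{1/10}$-smooth integers in $(L^{J_1},L^{2J_1}]$, and that $\mu$ is supported on primes in $(L^{J_2},L^{2J_2}]$. Then
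$$\sum_a\frac1a\Big|\sum_{b\sim B}\frac{\beta_b}bg(ab+h)\Big|^2\ll L^{-A}$$
for $0<|h|\le L^A$, $L^{J_3}\le B\le X^{\varepsilon_0}$ and $|\beta_b|\le1$.
\end{proposition}

\subsection{A determinant equation}
We change the sign of $h$, absorb $B/b$ in $\beta_b$, and put
$$\Phi(a)=\frac1B\sum_{b\sim B}\beta_bg(ab-h)\ll1.$$
Fix a smooth $\phi\ge0$, supported on $[1/2,4]$ and equal to $1$ on $[1,2]$. It suffices to prove that
\begin{equation}\label{goal}
\sum_a\phi(a/U)|\Phi(a)|^2\ll UL^{-A-1}
\end{equation}
whenever $x=UB$ satisfies $X^{1/10}\ll x\ll X$.

Let $\alpha_a=\phi(a/U)\overline{\Phi(a)}$ and $w=\alpha*\beta$. Then $w\ll L$, and the left side of \eqref{goal} is $B^{-1}\sum_nw(n)g(n-h)$. Split $\lambda$ and $\mu$ into dyadic ranges $s\sim P$ and $q\sim Q$, and put $E=PQ$. By Cauchy--Schwarz, which removes $u$, it is enough to show that
\begin{equation}\label{Sigma}
\Sigma:=\sum_k\Big|\sum_{s\sim P,\ q\sim Q}\lambda_s\mu_qw(sqk+h)\Big|^2\ll ExP^{-1/10}.
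\end{equation}
Put $R=L^{14J_1}$. We have $|h|,L\le P^{1/100}$ and $P^7\le R$. By taking $C$ large we may assume that $Q$ exceeds any given absolute power of $R$, and that $B\ge L^{J_3}$ exceeds any given absolute power of $Q$.

Expand the square. The terms with $q=q'$ or $(s,s')>P^{1/8}$ contribute $O(L^2ExP^{-1/8})$, and we exclude them from now on. In the other terms, $n=s'q'k+h$ and $n'=sqk+h$ hold for some $k$ if and only if
$$\Delta:=sqn-s'q'n'=h(sq-s'q')\qquad\text{and}\qquad s'\mid n-h.$$
Let $N=8|h|E$. Fix a smooth $0\le\psi\le1$, supported on $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Let $\mathfrak M\subset\mathbb R/\mathbb Z$ be the set of points within $R/N$ of a fraction with denominator at most $R$, and let $\mathfrak m$ be its complement. For $\mathfrak S\subset\mathbb R/\mathbb Z$ put
\begin{align*}
K_{\mathfrak S}&=\one_{s'\mid n-h}\,\psi(\Delta/N)\int_{\mathfrak S}e\big(\vartheta(\Delta-hsq+hs'q')\big)d\vartheta,\\
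\Sigma_{\mathfrak S}&=\sum_{s,q,s',q'}\overline{\lambda_s\mu_q}\,\lambda_{s'}\mu_{q'}\sum_{n,n'}w(n)\overline{w(n')}K_{\mathfrak S}.
\end{align*}
The remaining terms of $\Sigma$ add up to $\Sigma_{\mathfrak M}+\Sigma_{\mathfrak m}$. Note that $K_{\mathfrak M}\ll R^3/N$.

\subsection{The major arcs}
We first show that $\alpha$ inherits the uniformity of $g$.

\begin{lemma}\label{typeI}
If $r\le R^2$ and $\cT\subset[-xR^2,xR^2]$ has measure at most $X^{4\varepsilon_0}$, then
$$\int_{\cT}\Big|\sum_{a\equiv c\ (r)}\alpha_aa^{it}\Big|^2dt\ll U^2Q^{-1/2}.$$
\end{lemma}

\begin{proof}
Let $\xi$ be a unit vector of $L^2(\cT)$, and let $V(y)=\phi(y/U)\int_{\cT}\xi(t)y^{-it}dt$. By Plancherel's identity, $\int|V|^2dy\ll U$. Put $V_b(n)=V((n+h)/b)\one_{n+h\equiv bc\ (r)}$. By duality we must show that
$$\sum_{b\sim B}\beta_b\sum_ng(n)V_b(n)\one_{b\mid n+h}\ll xQ^{-1/4}.$$
Write $\one_{b\mid n+h}=1/b+\omega_b(n)$.

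For $t\in\cT$, the function $(y/x)\phi((y+h)/(bU))(1+h/y)^{-it}$ is supported on $y\asymp x$, and its $j$-th derivative in $\log y$ is $O_j(R^{3j})$. It therefore equals $\int\Xi_t(\tau)y^{-i\tau}d\tau$ with $\Xi_t(\tau)\ll_j(1+|\tau|/R^3)^{-j}$. The range $|\tau|>X$ is negligible, and for $|\tau|\le X$ the set $\cT+\tau$ is thin. By Cauchy--Schwarz in $t$ and the uniformity of $g$, the term $1/b$ contributes $O(xR^3L^{-J_3/2})$, which is acceptable.

For the term $\omega_b$, split the bounded function $\lambda*\mu$ into dyadic ranges $d\sim D$. Here $Q^{1/2}\le D\le B^{1/2}$. By Cauchy--Schwarz, the square of the contribution of one range is
\begin{equation}\label{disp}
\ll\frac xD\sum_{d,d',b,b'}\Big|\sum_k\omega_b(dk)\omega_{b'}(d'k)V_b(dk)\overline{V_{b'}(d'k)}\Big|.
\end{equation}
Split $k$ into classes modulo $bb'r$, and apply (Q1) under the integrals defining $V$. The sum of $V((dk+h)/b)\overline{V((d'k+h)/b')}$ over one class is
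$$\frac{I}{bb'r}+O\Big(\frac xDR^3X^{4\varepsilon_0-c_0}\Big),$$
where $I\ll x/D$ is the corresponding integral, which does not depend on the class. The mean of $\omega_b(dk)\omega_{b'}(d'k)$ modulo $bb'$ is $0$ if $b\ne b'$. If $b=b'$, it is $-1/b^2$ for $d\ne d'$, and it lies in $[0,1/b]$ for $d=d'$. So \eqref{disp} is
$$\ll(x/D)^2\big(D+D^2/B+D^2B^4R^5X^{4\varepsilon_0-c_0}\big)\ll x^2/D.$$
Taking square roots and summing over $D$ proves the Lemma.
\end{proof}

We now bound $\Sigma_{\mathfrak M}$. Given $s,q,s',q',n$, there are $O(|h|)$ values of $n'$ with $|\Delta|\le N$. So restoring the terms $q=q'$ costs $O(R^4x)$.

Fix $s,s'$ and $\vartheta=c/r_0+\zeta$, with $r_0\le R$ and $|\zeta|\le R/N$. Split $q,q',n,n'$ into classes modulo $r=r_0s'$. The variables are then linked only through $\psi(\Delta/N)e(\zeta\Delta)$. Put
$$T=\frac{Ex}N=\frac x{8|h|},\qquad y=T\log\frac{sqn}{s'q'n'},\qquad y'=\log\frac{s'q'n'}{Ex},$$
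so that $\Delta/N=Te^{y'}(e^{y/T}-1)$. After inserting a smooth cutoff to the range $y'\ll1$ in which we work, the linking factor is a function of $(y,y')$ with bounded support and $j$-th derivatives $O_j(R^j)$. Fourier inversion writes the sum over $q,q',n,n'$ as the integral of
$$\mathcal Q(T\xi)\mathcal W(T\xi)\overline{\mathcal Q'(T\xi-\xi')\mathcal W'(T\xi-\xi')}$$
against a weight $O_j((1+(|\xi|+|\xi'|)/R)^{-j})$. Here $\mathcal Q(t)=\sum_{q\sim Q}c_qq^{it}$ with $c_q\ll1$, $\mathcal W(t)=\sum_{n\equiv c'\,(r)}w(n)n^{it}$, and $\mathcal Q',\mathcal W'$ have the same form. By the mean value theorem for $\mathcal W$ and $\mathcal W'$, the range $|\xi|+|\xi'|>R^2$ contributes $O_j(R^{5-j}Q^2x)$. Hence
\begin{equation}\label{major}
\Sigma_{\mathfrak M}\ll Qx+\frac{R^{O(1)}}{Qx}\max_{\mathcal Q,\mathcal W}\int_{|t|\le xR^2}|\mathcal Q(t)\mathcal W(t)|^2dt,
\end{equation}
with an absolute exponent of $R$.

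Let $\cT$ be the set of $|t|\le xR^2$ with $|\mathcal Q(t)|>Q^{1-\varepsilon_0}$. By the mean value theorem, the integral outside $\cT$ is $O(R^3Q^{2-2\varepsilon_0}x^2)$. The same theorem applied to $\mathcal Q^k$, with $k=\lceil\log(xR^2)/\log Q\rceil$, shows that $\cT$ has measure at most
$$O(k)^kQ^{2\varepsilon_0k}\le Q^{3\varepsilon_0k}\le X^{4\varepsilon_0}.$$
Splitting both factors of $w=\alpha*\beta$ into classes modulo $r$, we deduce from Lemma \ref{typeI} that $\int_{\cT}|\mathcal W|^2dt\ll R^{O(1)}x^2Q^{-1/2}$. Now \eqref{major} gives $\Sigma_{\mathfrak M}\ll Qx=Ex/P$, as required.

\subsection{The minor arcs as a bilinear form}
Write $n=ab'$ and $n'=a'b$, and put $m=qa$, $m'=q'a'$. Then
$$\Delta=smb'-s'm'b,$$
and $s'\mid n-h$ becomes $s'\mid mb'-hq$. In this form $K_{\mathfrak S}$ makes sense for all integers $m,m'$, whether or not they are divisible by $q,q'$.

Call $(m,b)$ \emph{degenerate} if there are integers $(k,l)\ne(0,0)$ with
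\begin{equation}\label{degenerate}
km\equiv l\pmod b,\qquad|k|\le BQ^{-1/3},\qquad|l|\le Q^{1/4}.
\end{equation}
For each $b$, there are $O(BQ^{-1/12})$ degenerate classes $m\bmod b$.

We remove the terms in which $(qa,b)$ is degenerate. Fix $s,q,s',q'$ and a value $0<|\Delta|\le N$. Since $b\nmid\Delta$, the prime $b$ and the class $a\bmod b$ determine $b'$, and then $a\bmod q'$. Finally $a$ determines $a'$. So the number of degenerate terms is
$$\ll B\cdot BQ^{-1/12}\cdot U/(BQ)=xQ^{-13/12}.$$
If $\Delta=0$, then $q'\mid n$, so there are $O(L^2x/Q)$ terms. We have $|K_{\mathfrak m}|\le\one_{\Delta=h(sq-s'q')}+O(R^3/N)$, and $sq\ne s'q'$. Thus the degenerate terms contribute $O(ExR^4Q^{-1/12})$. The same holds for $(q'a',b')$.

By averaging over random partitions, we may replace the condition $q\ne q'$ by $q\in\mathcal Q_1$ and $q'\in\mathcal Q_2$, for two disjoint sets of primes. This costs a factor $4$.

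Let $D=\prod_{p\le L^{1/10}}p^{\lceil L^{1/10}\rceil}$. Then $\log D\ll L^{1/5}$, and every $s$ in the support of $\lambda$ divides $D$. Since $ss'$ has $O(\log L)$ prime factors, the proportion $\pi(s,s')$ of divisors $d$ of $D$ for which $ds'/s$ is again a divisor of $D$ is at least $1/2$.

A \emph{row} is a tuple $(d,m,b,q)$ with $d\mid D$, $m\in\mathbb Z$, $b\sim B$, $q\in\mathcal Q_1$ and $(m,b)$ not degenerate. Its \emph{position} is $\xi=dm/b$, and its \emph{class} is the pair $(q,\xi\bmod q)$. \emph{Columns} are defined in the same way with $\mathcal Q_2$. Let $\bA$ be the matrix with entries
$$\frac1P\sum_{\substack{s,s'\sim P,\ ds'=d's\\ (s,s')\le P^{1/8}}}\frac{\overline{\lambda_s}\lambda_{s'}}{\pi(s,s')}K_{\mathfrak m}.$$
These entries have absolute value at most $1$, and in each term
\begin{equation}\label{position}
\xi-\xi'=\frac{d\Delta}{sbb'}.
\end{equation}
On rows and on columns put $F(d,qa,b,q)=\overline{\mu_q}\alpha_a\overline{\beta_b}$, and $F=0$ if $q\nmid m$. What is left of $\Sigma_{\mathfrak m}$ is
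\begin{equation}\label{form}
\frac P{\tau(D)}\sum_{i,i'}F(i)\bA(i,i')\overline{F(i')},\qquad\text{where }\sum|F|^2\ll\tau(D)Qx
\end{equation}
and $\tau(D)$ is the number of divisors of $D$. The vector $F$ is supported on the classes $(q,0)$.

\begin{lemma}\label{norms}
Let $\delta=P^{-1/4}$. Then:
\begin{itemize}
\item[(i)] $\|\bA\|\le\delta Q$;
\item[(ii)] the restriction of $\bA$ to one class of rows, or to one class of columns, has norm at most $\delta\sqrt Q$;
\item[(iii)] the restriction to one class of rows and one class of columns has norm at most $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $s,s'$ and the residues of $m,q,b'$ modulo $s'$, in $O(P^5)$ ways. Then $d$ and $d'$ determine each other. Parseval's identity in $q$ and in $q'$ gives
$$\|\bA\|\ll P^4\sup_{s,s'}\sup_{\vartheta\in\mathfrak m}\big\|\big(\psi(\Delta/N)e(\vartheta\Delta)\big)\big\|.$$
The last matrix is indexed by the vectors $v=(sm,b)$ and $v'=(s'm',b')$, and $\Delta=\det(v,v')$. It suffices to show that its norm is $O(NL/R)$.

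An entry vanishes unless $|sm/b-s'm'/b'|\le N/B^2$. We may therefore restrict to a block in which all these fractions lie in an interval of length $2N/B^2$. Let $v_0=(sm_0,b_0)$ index one of its rows. All the vectors of the block lie in
$$\{v=(v_1,v_2):|v_2|\le2B,\ |\det(v,v_0)|\le8N\},$$
a parallelogram of area $\asymp N$. Let $1/N_1\le1/N_2$ be its successive minima with respect to $\mathbb Z^2$, so that $N_1N_2\asymp N$. A shortest vector $v$ satisfies
$$|sv_2|\ll PB/\sqrt N,\qquad|\det(v,v_0)|\le8N/N_1,\qquad sv_2m_0\equiv-\det(v,v_0)\pmod{b_0}.$$
As $(m_0,b_0)$ is not degenerate, $N_1\ll NQ^{-1/4}$, and hence $N_2\gg Q^{1/4}$.

In a basis attaining the minima, our vectors have coordinates $y_i\ll N_i$, and $\Delta=\pm(y_1y_2'-y_2y_1')$. So $(e(\vartheta'\Delta))$ is a submatrix of a tensor product of two matrices as in (Q4). If $|\vartheta'-\vartheta|\le R/(2N)$, Dirichlet's theorem gives a reduced fraction with $r\le2N/R$ and $|\vartheta'-c/r|\le R/(2Nr)$. Since $\vartheta\in\mathfrak m$, we have $r>R$. So the norm is $O(NL/R)$ for these $\vartheta'$, and it is $O(N)$ for all $\vartheta'$. Fourier inversion of $\psi$ proves (i).

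For (ii) and (iii), write $K_{\mathfrak m}=K_{\mathbb R/\mathbb Z}-K_{\mathfrak M}$ and apply Schur's test to each part. We estimate row sums; column sums are symmetric.

Consider $K_{\mathfrak M}$. Given a row and $s,s'$, the condition $|\Delta|\le N$ confines the reduced fraction $m'/b'$ to an interval of length $O(|h|Q/B^2)$. Distinct such fractions that are congruent modulo $q'$ differ by at least $Q/(4B^2)$. Hence the absolute row sum over one class is $\ll P|h|R^3/N\ll R^3/Q$. Over all $O(Q^2)$ classes it is $O(R^3Q)$. These bounds are more than enough.

The kernel $K_{\mathbb R/\mathbb Z}$ is the indicator of the symmetric condition
\begin{equation}\label{edge}
s(mb'-hq)=s'(m'b-hq')\equiv0\pmod{ss'}.
\end{equation}
Fix a row and $s,s'$, and count the solutions $(b',q')$, which determine the column. If there is one, then $(m,s')\mid h$, and $b'$ is determined modulo $s''=s'/(m,s')\ge P/|h|$. The difference of two solutions is $(s''k,l)$, where
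$$ss''km\equiv-hs'l\pmod b,\qquad|k|\le B/s'',\qquad|l|\le Q.$$
The congruence defines a lattice of covolume $b$. It has no nonzero point in this box dilated by $P/Q$, for such a point would give a solution of \eqref{degenerate}. So the box contains $O(1+Q/P+Q/s'')=O(|h|Q/P)$ lattice points. Summing over $s,s'$, the absolute row sum is $O(|h|Q)$.

Now fix also the class of the column. By \eqref{position} and \eqref{edge},
$$\xi'\equiv\xi-\frac{dhq}{bb'}\pmod{q'},$$
so $b'$ is determined modulo $q'$. Take two solutions $(s_i,s_i',b_i')$, and write $b_1'-b_2'=kq'$ with $|k|\le B/Q$. Reducing \eqref{edge} modulo $b$ gives
$$s_1s_2km\equiv h(s_1s_2'-s_2s_1')\pmod b.$$
Since $(m,b)$ is not degenerate, $k=0$ and $s_1/s_1'=s_2/s_2'$. There are therefore at most $P^{1/8}$ solutions, and the absolute row sum over one class is $O(P^{-7/8})$. Schur's test gives (ii) and (iii).
\end{proof}

\subsection{Random residue classes}
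Put $Y=\exp(L^{1/4})$, and take a submatrix of $\bA$ with at most $Y^2$ rows and at most $Y^2$ columns. For $q\in\mathcal Q_1\cup\mathcal Q_2$, choose independent uniform residues $c_q\bmod q$, and keep only the classes $(q,c_q)$. We claim that the resulting matrix $\bA_c$ satisfies
\begin{equation}\label{sample}
\mathbb P\big(\|\bA_c\|>7L\delta\big)\le Y^32^{-L}.
\end{equation}
Indeed, suppose that we sample the columns of a matrix $\mathbf N$, whose blocks of columns are $\mathbf N_{q',c}$. Applying (Q5) to the matrices $\mathbf N_{q',c_{q'}}\mathbf N_{q',c_{q'}}^*$, we find that the squared norm of the sampled matrix is at most
$$6\|\mathbf N\|^2/Q+L\max_{q',c}\|\mathbf N_{q',c}\|^2,$$
except with probability $Y^22^{-L}$. By Lemma \ref{norms}, after sampling the columns the whole matrix has squared norm at most $7L\delta^2Q$, and each class of rows has squared norm at most $7L\delta^2$. We then sample the rows, which is an independent operation, and obtain \eqref{sample}.

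It remains to pass from random classes to the classes $(q,0)$. Let $\ell=Y/B^2$. By \eqref{position}, an entry of $\bA$ vanishes unless $|\xi-\xi'|\le\ell$. The \emph{window at $y$} consists of the rows with $\xi\in[y,y+\ell)$ and the columns with $\xi'\in[y-\ell,y+2\ell)$. The fractions $m/b$ are $1/(4B^2)$-spaced, so a window has at most $Y^2$ rows and columns. Let $\bA_y$ be the restriction of $\bA$ to the classes $(q,0)$ of this window.

For an integer $j$, the map $m\mapsto m+jbD^2/d$ translates every position by $jD^2$. It preserves $\Delta$, $m\bmod b$ and $m\bmod s'$, so it preserves $\bA$. Thus $\bA_{y+jD^2}$ is a copy of the window at $y$, sampled with $c_q=-jD^2$.

Fix $0\le y<D^2$, and let $j$ be uniform in $[0,\mathcal J)$, where $\mathcal J=\lceil UY/B\rceil\ge X^{1/20}$. Let $k=\lceil L^{1/3}\rceil$. The trace of $(\bA_{y+jD^2}\bA_{y+jD^2}^*)^k$ is a sum of at most $Y^{4k}$ terms. Each is a constant of modulus at most $1$ times the indicator of a system of congruences for $j$ modulo some primes $q$. By the Chinese Remainder Theorem, the mean of this indicator is within $1/\mathcal J$ of its mean for independent $c_q$. So, by \eqref{sample}, the mean of the trace is at most
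$$Y^2(7L\delta)^{2k}+Y^{4k+3}2^{-L}+Y^{4k}/\mathcal J\le2Y^2(7L\delta)^{2k}.$$
By Markov's inequality, the proportion of $j$ with $\|\bA_{y+jD^2}\|>14L\delta$ is at most $2Y^24^{-k}\le Y^{-10}$.

The support of $F$ has positions between $QU/(4B)$ and $8DQU/B$. Hence the double sum in \eqref{form} equals
$$\frac1\ell\int_0^{\mathcal JD^2}\sum_{i,i'}F(i)\bA_y(i,i')\overline{F(i')}\,dy.$$
The $y$ with $\|\bA_y\|\le14L\delta$ contribute $O(L\delta\tau(D)Qx)$. The others contribute $\ll\ell^{-1}\mathcal JD^2Y^{-10}Y^4\ll x$. So \eqref{form} is $O(LP^{-1/4}Ex)$. This proves \eqref{Sigma}, and with it Proposition \ref{typeII}. \qed

\section{From test functions to modified characters}\label{end}

\subsection{The first test function}\label{first}
Let $J_1,J_2,J_3$ be the exponents of Proposition \ref{typeII} for $A=20$, and fix $C_0=J_3$. Let $J_1',J_2',J_3'$ be the exponents for $A'=8C_0+50$.

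\begin{lemma}\label{weak}
There are a primitive character $\chi$ and a real $t$ such that the numbers $\epsilon_p=f(p)p^{-it}-\chi(p)$ satisfy
$$\sum_{L<p\le X}|\epsilon_p|^2/p\ll1.$$
\end{lemma}

\begin{proof}
Put $y=L^{2J_3'}$ and $W=L^{2J_3'+4}$. Let $\mathcal X(T)$ be the set of functions $\chi(n)n^{it}$ with $\chi$ of modulus at most $L^{J_3'}$ and $|t|\le T$. Let $\mathcal D$ be the set of products $d=d_0p'$, where $X^{1/40}<p'\le X^{1/20}$, and $d_0\le X^{1/20}$ has all its prime factors in $(y,X^{1/2000}]$. Let $\mathbb E_d$ be the average over $\mathcal D$ with weights proportional to $1/d$. By Markov's inequality for $\log d_0$, the restriction $d_0\le X^{1/20}$ removes at most a proportion $1/50$ of the weight. In particular $\Sigma_0:=\sum_{d\in\mathcal D}1/d\asymp L/\log y$.

We claim that for every large $X$ there is $\varphi\in\mathcal X(2X^2)$ with
\begin{equation}\label{claim}
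|c(\varphi)|>1/2,\qquad\text{where }c(\varphi):=\mathbb E_df(d)\overline{\varphi(d)}.
\end{equation}
Assuming that there is none, we construct a test function correlating with $f$.

\emph{Removing the characters from $f$.} Let $r^*$ be the least common multiple of the integers up to $L^{J_3'}$. Let $\mathbb G=(\mathbb Z/r^*\mathbb Z)^\times\times\mathbb R_{>0}$, with the product of the uniform probability and the measure $dv/(Lv)$. Positive integers coprime to $r^*$ are points of $\mathbb G$, and each $\varphi$ is a character of $\mathbb G$.

Call a function on $\mathbb G$ \emph{simple} if it is a linear combination, with coefficients of total size $L^{O(1)}$, of functions $\chi(v)v^{it}\one_J(v)$. Here $\chi$ has conductor $L^{O(1)}$, $|t|\le X^3$, and $J\subset[X^{1/40},X]$ is an interval. By (Q2), for simple $V$ and every fixed $A$,
\begin{equation}\label{equi}
\cE(V):=\sum_pV(p)\frac{\log p}{Lp}=\int_{\mathbb G}V+O(L^{-A}).
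\end{equation}

Let $I=(X^{3/10},X^{2/5}]$. Among the functions $V=\sum_ic_i\varphi_i\one_I$ with $\varphi_i\in\mathcal X(X^2)$ and $\sum|c_i|\le W$, choose $V_0$ minimizing $\cE(|f\one_I-V|^2)$. Their restrictions to the primes form a compact convex set. So $V_0$ exists, and $\operatorname{Re}\cE((f\one_I-V_0)\overline{(V-V_0)})\le0$ for each such $V$. Taking $V=0$, and then unimodular multiples of $W\varphi\one_I$, we get
\begin{equation}\label{proj}
\int_{\mathbb G}|V_0|^2\le\frac1{10}+o(1),\qquad|\cE((f\one_I-V_0)\overline\varphi)|\le\frac1W\quad(\varphi\in\mathcal X(X^2)).
\end{equation}

Put $V_1(v)=\mathbb E_df(d)V_0(v/d)$. This function is simple, and supported on $(X^{3/10},X^{1/2}]$. It is also bounded, because \eqref{equi} in the variable $p'$ gives
$$|V_1(v)|^2\le\mathbb E_d|V_0(v/d)|^2\ll1.$$
Its Fourier transform is $c(\varphi)\widehat{V_0}(\varphi)$, and $\widehat{V_0}$ has $L^2$ mass $o(1)$ outside $\mathcal X(2X^2)$. Since \eqref{claim} fails, Plancherel's identity gives $\int_{\mathbb G}|V_1|^2\le1/40+o(1)$.

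Define a bounded function $u_1$, supported on the products $dp$ with $d\in\mathcal D$ and $p>X^{1/5}$, by
$$u_1(dp)=\frac{\log p}L\big(f(dp)\one_I(p)-V_1(dp)\big).$$
By \eqref{equi} and \eqref{proj}, for $\varphi\in\mathcal X(X^2)$,
\begin{equation}\label{pseudo}
\frac1{\Sigma_0}\sum_n\frac{u_1(n)\overline{\varphi(n)}}n=c(\varphi)\Big(\cE(f\one_I\overline\varphi)-\int_{\mathbb G}V_0\overline\varphi\Big)+O\Big(\frac1W\Big)\ll\frac1W.
\end{equation}
On the other hand, by Cauchy--Schwarz and \eqref{equi},
\begin{equation}\label{corr}
\frac1{\Sigma_0}\Big|\sum_n\frac{u_1(n)\overline{f(n)}}n\Big|\ge\frac1{10}-\Big(\frac15\cdot\frac1{40}\Big)^{1/2}-o(1)\ge\frac1{50}.
\end{equation}

\emph{Adding small prime factors.} Let $\pi_0,\dots,\pi_4$ be the restrictions of $f$ to the primes in
$$(L^{1/20},L^{1/10}],\quad(L^{J_2},L^{2J_2}],\quad(L^{J_2'},L^{2J_2'}],\quad(L^{J_3'},L^{2J_3'}],\quad(X^{1/10},X^{1/5}],$$
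respectively. Let $f_0$ be the restriction of $f$ to the $y$-smooth $n\le X^{1/100}$ with no prime factor in these intervals. Put
$$g_0=f_0*\pi_0^{*20J_1'}*\pi_1*\pi_2*\pi_3,\qquad g=g_0*\pi_4*u_1.$$
Each integer has $O(1)$ representations in this convolution. So $g$ is bounded, and so is any convolution of some of its factors. Also $g$ is supported on $[X^{1/10},X^{3/4}]$. Since $\sum g_0(n)\overline{f(n)}/n\asymp\log y$, \eqref{corr} gives $|\langle f,g\rangle|\gg1$.

The function $g$ is $J_3'$-uniform. To see this, fix the variable of $g_0$, and detect the congruence modulo $r$ in the other variables by Dirichlet characters. Apply \eqref{pseudo} to $u_1$, and \eqref{HM} to the dyadic pieces of $\pi_4$. The $L^2(\cT)$ norm in question is then $O(rL^3/W)=O(L^{-J_3'-1})$.

We check that $g$ is a test function of size $1$. Condition (T1) is clear. Condition (T3) is Proposition \ref{typeII} with $\lambda=\pi_0^{*20J_1}$ and $\mu=\pi_1$. For (T2), let $k=b'h-bh'\ne0$ and $g_1(n)=g(n/b')\one_{b'\mid n}$. The function $g_1$ is also $J_3'$-uniform, and the sum in (T2) equals
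$$b'\sum_{n\equiv h'\ (b')}\frac{\overline{g(n)}}ng_1(bn+k)+O(X^{-1/20}).$$
Open the factor $\pi_3$ of $g$, writing $n=pa$. Split $p$ dyadically and $a$ into classes modulo $b'$. Apply Cauchy--Schwarz, and then Proposition \ref{typeII} to $g_1(p\cdot ba+k)$, with exponent $A'$, $\lambda=\pi_0^{*20J_1'}$ and $\mu=\pi_2$. This gives $O(z^3L^{2-A'/2})=O(L^{-20})$.

Now use Lemma \ref{key}, with $f'$ the restriction of $f$ to the $z$-smooth integers. These have density $O(X^{-c})$, for some $c>0$, in the ranges where $G$ is supported. So $\langle f',G-g\rangle=o(1)$. Taking $H=\theta L^2$, we get $1\ll o(1)/\sqrt\theta+\sqrt\theta$. This is false for a small fixed $\theta$ and large $X$, which proves \eqref{claim}.

\emph{Fixing the character.} By \eqref{claim}, the average of $f\overline\varphi$ over $d_0$ exceeds $1/2$ in modulus. Removing the restriction $d_0\le X^{1/20}$, we obtain
$$\prod_{y<p\le X^{1/2000}}\frac{1-1/p}{|1-f(p)\overline{\varphi(p)}/p|}\gg1.$$
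By Mertens' theorem, there are therefore a primitive $\chi_X$ of conductor at most $L^{J_3'}$ and $|t_X|\le2X^2$ with
$$\sum_{L<p\le X}|f(p)-\chi_X(p)p^{it_X}|^2/p\ll1.$$
If $X\le X'\le X^2$, the triangle inequality and (Q2) give
$$\int_{L^{0.9}}^L\big(1-\one_{\chi_X=\chi_{X'}}\cos((t_X-t_{X'})v)\big)\frac{dv}v\ll1.$$
This forces $\chi_X=\chi_{X'}$ and $t_X-t_{X'}\ll1/L$. Hence $\chi_X$ is eventually a fixed $\chi$, and $t_X=t+O(1/L)$ for a fixed $t$. Since $\sum_{p\le X}|p^{i(t_X-t)}-1|^2/p\ll1$, the Lemma follows.
\end{proof}

\subsection{The second test function}
Let $q_0$ be the conductor of $\chi$. We now play the small primes against the large ones.

\begin{lemma}\label{strong}
There is $0<\delta<1/2$ such that $\sum_p|\epsilon_p|p^{\delta-1}<\infty$.
\end{lemma}

\begin{proof}
Put $\eta(u,v)=\sum_{u<\log p\le v}|\epsilon_p|^2/p$ and $C_1=C_0+5$. We first prove that
\begin{equation}\label{recursion}
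\eta(C_1\log L,4C_1\log L)\ll\eta^{1/8}+L^{-1/3},\qquad\text{where }\eta:=\eta\big(L/(\log L)^2,2L\big).
\end{equation}
The left side is $O(1)$, so we may assume that $\eta$ is less than a small constant. Split the primes in $(L^{C_1},L^{4C_1}]$ into $O(1)$ sets $\mathcal P$, for each of which $\sigma^2:=\sum_{p\in\mathcal P}|\epsilon_p|^2/p$ is less than a small constant. It suffices to bound one such $\sigma^2$, and we may assume that $\sigma\ge1/L$.

Let $y_0$ be as in (Q3). Define completely multiplicative functions $f_1$ and $f'$ by
$$f_1(p)=\begin{cases}\chi(p)p^{it}&\text{if }p\in\mathcal P\text{ or }p>y_0,\\ f(p)&\text{otherwise,}\end{cases}\qquad
f'(p)=\begin{cases}\chi(p)p^{it}&\text{if }p>z,\\ f(p)&\text{otherwise.}\end{cases}$$
Put $f_2=f\overline{f_1}$ and
$$\omega(n)=\sum_{p\in\mathcal P}(f_2(p)-1)\Big(\one_{p\mid n}-\frac1p\Big),\qquad g(n)=f_1(n)\omega(n)\one_{X^{1/2}<n\le X}.$$
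Note that $|f_2(p)-1|=|\epsilon_p|$ on $\mathcal P$, and that $g\ll L$.

We apply (Q3) with $r=q_0^{\lceil(\log L)^2\rceil}$. Outside an event of probability $O(L^{-A})$, the values $f_1(n)n^{-it}$ and $f'(n)n^{-it}$ are determined by $n\bmod r$ and by the exponents in $n$ of the primes $p\le y_0$ outside $\mathcal P$. In the model they are therefore independent of the values of $\omega$. Moreover, in the model:
\begin{itemize}
\item for $b\le z$, $\omega(ab+h)$ has mean zero and variance at most $\sigma^2$;
\item in the setting of (T2), no $p\in\mathcal P$ divides $bh'-b'h$, so $\omega(ab+h)\overline{\omega(ab'+h')}$ has mean $O(L^{-C_1})$;
\item in the setting of (T3), if $b\ne b'$, at most $L$ primes of $\mathcal P$ divide $b-b'$, so $\omega(ab+h)\overline{\omega(ab'+h)}$ has mean $O(L^{1-C_1})$.
\end{itemize}
The terms $b=b'$ in (T3) contribute $O(L^3/z)$. The factor $((ab+h)/(ab'+h'))^{it}$ is constant up to $O(X^{-1/3})$. It follows that $g$ is a test function of size $\sigma$, and that $\langle f',G-g\rangle\ll1/L$.

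Let $m=L^{-1}\sum_{X^{1/2}<n\le X}f_2(n)/n$. The same sum restricted to multiples of $p$ is $f_2(p)(m+O(L^{-1}\log p))/p$. Hence
$$\langle f,g\rangle=\sigma^2m+O(L^{-1}\log L).$$
Write $f_2=e^{i\theta}$, with $\theta$ completely additive and $|\theta(p)|\le\pi$. Then $\sum_{p\le X}\theta(p)^2/p\ll\sigma^2+\eta$. For $X^{1/2}\le x\le X$, the sum $\sum_{p\le x}\theta(p)/p$ varies by $O(\sqrt\eta)$. By the Tur\'an--Kubilius inequality, $\theta$ is within $O(\sigma+\sqrt\eta)$ of a single constant in mean square on this range. So $|m|\ge1/4$.

By Cauchy--Schwarz, $\kappa\ll\sqrt\eta$. Lemma \ref{key} with $H=L^2\min\{L,\eta^{-1/8}\}$ gives $\sigma^2\ll\sigma\eta^{1/16}+L^{-1/3}$. This proves \eqref{recursion}.

We use \eqref{recursion} twice. Let $v$ be large. As $\log L$ runs over $[v,2v]$, the intervals $(L/(\log L)^2,2L]$ stay in $(3v,e^{3v}]$, and at least $\sqrt v$ of them are pairwise disjoint. By Lemma \ref{weak}, one of them has $\eta\ll v^{-1/2}$. So \eqref{recursion} gives $\eta(2C_1v,4C_1v)\ll v^{-1/16}$. Summing dyadically,
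$$\eta(v,\infty)\ll v^{-1/16}.$$
Inserting this in \eqref{recursion}, we get $\eta(C_1\log L,4C_1\log L)\ll L^{-1/200}$ for all large $L$. Hence $\sum_p|\epsilon_p|^2p^{3\delta-1}$ converges for some small $\delta>0$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Completion of the proof}
Put $\tilde f(n)=f(n)n^{-it}$ and $S=\{p:\epsilon_p\ne0\}$. The set $S$ contains every prime factor of $q_0$.

\begin{proof}[Proof of Theorem \ref{structure}]
We have $\tilde f=\chi*\gamma$, where $\gamma$ is multiplicative and $\gamma(p^j)=\epsilon_p\tilde f(p)^{j-1}$. By Lemma \ref{strong}, $\sum_d|\gamma(d)|d^{\delta-1}<\infty$. If $q_0=1$, then $\tilde f$ has the nonzero mean value $\prod_p(1-1/p)/(1-\tilde f(p)/p)$. This gives $|M(x)|\gg x$, contrary to \eqref{hyp}. So $q_0>1$, and then $M(x)\ll x^{1-\delta}$.

Suppose that $S$ contains two primes $p_1\ne p_2$, and let $k=p_1^ip_2^j$ with $i,j\ge1$. The function $m\mapsto\chi(m)e(dm/(q_0k))$ has period $q_0k$. Its mean is $\one_{k\mid d}\,\overline\chi(d/k)\tau(\chi)/q_0$, where $\tau(\chi)\ne0$ is the Gauss sum. Therefore
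$$\sum_{n\le x}\tilde f(n)e\Big(\frac n{q_0k}\Big)=c_kx+O(kx^{1-\delta}),$$
where
$$c_k=\frac{\tau(\chi)\gamma(k)}{q_0k}\prod_{p\mid k}\frac1{1-\tilde f(p)\overline\chi(p)/p}\prod_{p\nmid k}\frac{1-|\chi(p)|^2/p}{1-\tilde f(p)\overline\chi(p)/p}.$$
The product converges absolutely, and $k|c_k|$ is a positive constant independent of $i,j$. Summation by parts now gives, for large $x$ and all such $k\le x^{\delta/3}$,
$$\Big|\sum_{n\sim x}M(n)n^{-it}e\Big(\frac n{q_0k}\Big)\Big|=\frac{|c_k|x+O(kx^{1-\delta})}{|1-e(1/(q_0k))|}\gg x.$$
There are $\gg(\log x)^2$ of these frequencies, and they are $1/x$-spaced. By the large sieve,
$$\sum_{n\sim x}|M(n)|^2\gg x(\log x)^2$$
for all large $x$, contrary to \eqref{hyp}. Hence $S=\{p\}$ for some prime $p$, and $q_0$ is a power of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $M(x)=o(\log x)$. Then \eqref{hyp} holds, so $\tilde f$ is a modification of $\chi$ at a single prime $p$, and $q_0>1$ is a power of $p$. This case is known \cite[Corollary 1.6]{KMPT}. For completeness we give a digit argument in the spirit of \cite{BCC}.

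Let $\tilde M$ be the summatory function of $\tilde f$. For integers $y\ge0$ we have
\begin{equation}\label{digits}
\tilde f(p^ky+n)=\tilde f(n)\quad(1\le n\le p^k/q_0),\qquad\tilde M(pa)=\tilde f(p)\tilde M(a)\quad(q_0\mid a).
\end{equation}
Some multiple $a$ of $q_0$ has $\tilde M(a)\ne0$. Otherwise $\tilde f(q_0(y+1))=-\sum_{0<n<q_0}\tilde f(q_0y+n)$, and the right side has period $q_0$ in $y$. Then $\tilde f$ would have period $q_0$, so $\tilde f(q_0n)=\tilde f(q_0)$ for all $n$. This would make $\tilde f=1$, whereas $\chi$ is non-principal.

Fix $k$ with $p^k\ge2aq_0$. For a set $I\subset\{0,\dots,\ell-1\}$, put $x=a\sum_{j\in I}p^{jk}$. By \eqref{digits},
$$\tilde M(x)=\tilde M(a)\sum_{j\in I}\tilde f(p)^{jk}.$$
One of three arcs of length $2\pi/3$ contains $\tilde f(p)^{jk}$ for at least $\ell/3$ values of $j$. Taking these values as $I$, we get $|\tilde M(x)|\gg\ell$. Finally, with $N=p^{3k\ell}$, \eqref{digits} gives
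$$M(N+x)-M(N)=N^{it}\tilde M(x)+O(x^2/N).$$
The right side is $\gg\log N$ in modulus as $\ell\to\infty$. This contradicts $M(x)=o(\log x)$.
\end{proof}

\end{document}
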